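\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\FP}{\mathbf{P}}
\newcommand{\FI}{\mathbf{I}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\ang}[1]{\langle #1\rangle}

\begin{document}

\title[Large solutions of the relativistic Boltzmann equation in $\R^3_x$]
{Continuation and optimal decay of large bounded solutions to the soft potential relativistic Boltzmann equation in $\R^3_x$}
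\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the relativistic Boltzmann equation in $\R^3_x$ with cut-off soft cross-sections that decay like $g^{-b}$, in the energy-subcritical range $5/3<b<4$. We prove that a solution of any size can break down only by becoming unbounded. We also prove that every bounded solution whose data approach an equilibrium at spatial infinity converges to that equilibrium at the optimal rate $t^{-3/4}$. For fermions the bound is automatic, so global existence, uniqueness and optimal decay hold with no smallness or symmetry assumption.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

Near equilibrium the relativistic Boltzmann equation is well understood. Glassey \& Strauss \cite{GS93,GS95} treated hard potentials, and Strain \cite{S10} treated soft potentials on the torus. Strain \& Zhu \cite{SZ} then proved global existence and the optimal rate $t^{-3/4}$ for soft potentials in the whole space. All of these theorems need small data. For large data two things might go wrong. The distribution function might become unbounded. Or it might stay bounded while the gas implodes and sends energy to ever higher momenta. We prove that the second scenario does not occur, in finite or in infinite time, throughout the range of soft potentials where energy is subcritical. We then show that bounded solutions of arbitrary size decay at the rate found in \cite{SZ}. The Pauli principle excludes the first scenario, so for a gas of fermions our results are unconditional.

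We consider the Cauchy problem
\begin{equation}\label{RB}
\partial_tF+\hat p\cdot\nabla_xF=\CQ(F),\qquad F(0,x,p)=F_0(x,p),
\end{equation}
for $x,p\in\R^3$, where $p^0=\sqrt{1+|p|^2}$ and $\hat p=p/p^0$. The operator $\CQ$, defined in \eqref{Q}, contains a parameter $\hbar\in\{0,1\}$. The value $\hbar=0$ gives the equation studied in \cite{SZ}, and $\hbar=1$ gives the equation for fermions. The equilibria at rest are
\[
J(p)=\big(\hbar+e^{\alpha+\vartheta p^0}\big)^{-1},\qquad \alpha\in\R,\quad\vartheta>0 .
\]
We fix one of them. With $\varphi(y)=y\log y-y+1$, the relative entropy is
\[
\CH(t)=\iint\hh\,dp\,dx,\qquad
\hh=J\varphi\Big(\frac FJ\Big)+\hbar\,(1-J)\,\varphi\Big(\frac{1-F}{1-J}\Big),
\]
where the last term is absent if $\hbar=0$. The H-theorem says that $\CH$ does not increase. We will find the rate at which it tends to zero.

\subsection{Notation}
We identify $p$ with the four-vector $(p^0,p)$ and write
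\[
\ang{p,q}=p^0q^0-p\cdot q,\qquad g^2=2\ang{p,q}-2,\qquad s=g^2+4 .
\]
A collision takes $(p,q)$ to $(p',q')$ and conserves the total four-momentum. It is parametrized by the direction $\omega\in\mathbb S^2$ of $p'$ in the center of momentum frame, and $\theta$ is the scattering angle in that frame; see \cite{S11}. In particular
\begin{equation}\label{post}
p'^0=\frac{p^0+q^0}2+\frac g{2\sqrt s}\,\omega\cdot(p+q),\qquad q'^0=p^0+q^0-p'^0 .
\end{equation}
We abbreviate $F_*=F(q)$, $F'=F(p')$ and $F'_*=F(q')$. Then
\begin{equation}\label{Q}
\begin{gathered}
\CQ(F)=(1-\hbar F)\,Q_+-F\,Q_-,\\
Q_+=\int_{\R^3\times\mathbb S^2}\frac{g\sqrt s}{p^0q^0}\,\sigma(g,\theta)\,F'F'_*(1-\hbar F_*)\,dq\,d\omega,\\
Q_-=\int_{\R^3\times\mathbb S^2}\frac{g\sqrt s}{p^0q^0}\,\sigma(g,\theta)\,F_*(1-\hbar F')(1-\hbar F'_*)\,dq\,d\omega .
\end{gathered}
\end{equation}

Our weights are $w_k=(p^0)^k$, and $\|f\|_k$ is the supremum of $w_k|f|$ over $x$ and $p$. The invariant measure is $d\mu=dp/p^0$, and $|f|_r$ is the norm of $L^r(d\mu)$. We set $\CB_R=\{p^0\le R\}$. For $N\in\{2,4,8,\dots\}$ we set
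\[
\CA_N=\{N/2\le p^0<N\},\qquad f_N=f\ind_{\CA_N},
\]
so that $\mu(\CA_N)\approx N^2$. Sums over $N$, $U$ or $R$ run over these dyadic values. For $X=(t,x)$ and $\la\ge0$ we write $X-\la p=(t-\la p^0,x-\la p)$. A function evaluated at a negative time is read as zero. The Fourier transform is $\hat f(\xi)=\int e^{-ix\cdot\xi}f\,dx$. The symbols $\lesssim$, $\approx$, $C$ and $c$ have their usual meaning.

\subsection{Statement of the main results}
A \emph{solution} on $[0,T)$ is a continuous function $F$, with $\|F(t)\|_k$ locally bounded for some $k>4$, such that
\begin{equation}\label{mild}
F(X,p)=F_0(x-\hat pt,p)+\int_0^{t/p^0}p^0\,\CQ(F)(X-\la p,p)\,d\la .
\end{equation}

\subsection*{Hypothesis on the collision kernel}
{\it We fix $5/3<b<4$, and we always assume
\begin{equation}\label{upper}
0\le\sigma(g,\theta)\lesssim g^{-2}s^{1-b/2}.
\end{equation}
For the time decay we assume in addition
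\begin{equation}\label{lower}
\sigma(g,\theta)\gtrsim s^{-b/2}.
\end{equation}}

Examples are $\sigma\approx s^{-b/2}$ for all such $b$, and $\sigma\approx g^{-b}$ for $b\le2$. The value $b=2$ is the high energy law of scale invariant scattering, such as electromagnetic scattering with the small angles cut off.

\begin{theorem}\label{thmA}
Assume \eqref{upper} and let $k>4$. Let $F_0$ be continuous, with $F_0\ge0$, $\hbar F_0\le1$ and $\|F_0\|_k<\infty$. Then \eqref{RB} has a unique maximal solution on an interval $[0,T_*)$ with $\|F(t)\|_k$ locally bounded. It satisfies $F\ge0$ and $\hbar F\le1$. Moreover
\[
T_*<\infty\quad\Longrightarrow\quad\sup_{[0,T_*)\times\R^3_x\times\R^3_p}F=\infty .
\]
In particular $T_*=\infty$ when $\hbar=1$.
\end{theorem}

\begin{theorem}\label{thmB}
Assume \eqref{upper} and \eqref{lower}. Let $F_0$ be as in Theorem \ref{thmA}, with
\begin{equation}\label{data}
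|F_0(x,p)-J(p)|\le C_k(1+|x|)^{-4}(p^0)^{-k}\qquad\text{for every }k .
\end{equation}
If $\hbar=0$, suppose also that the maximal solution is bounded. Then the solution is global and, for every $k$,
\begin{equation}\label{rates}
\CH(t)\lesssim(1+t)^{-3/2},\qquad
\|w_k(F-J)\|_{L^\infty_p(L^2_x\cap L^\infty_x)}(t)\lesssim(1+t)^{-3/4}.
\end{equation}
If $\iint(F_0-J)(1,p,p^0)\,dp\,dx\ne0$ and $k\ge5$, then the reverse inequalities hold for large $t$.
\end{theorem}

The constants in \eqref{data} are arbitrary. Thus the data may have large entropy, and they may contain large regions of vacuum or of saturation. Theorem \ref{thmA} requires no decay in $x$, so it also covers periodic data.

The exponent $5/3$ comes from scaling. A cloud with $F\approx1$ and momenta of size $N$ has mean free path $N^{b-3}$. If it is at least one mean free path across, its energy is at least $N^4N^{3(b-3)}=N^{3b-5}$. This tends to infinity with $N$ exactly when $b>5/3$.

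Some questions are left open. We do not prove that solutions are bounded when $\hbar=0$, and we do not treat $b\le5/3$. The small data theorem of \cite{SZ} also allows more general angular factors and stronger singularities at $g=0$ than we do.

\subsection{Historical discussion}
Dudy\'nski and Ekiel-Je\.zewska introduced the relativistic hard and soft potentials \cite{DE88}. They also constructed renormalized solutions for large data \cite{DE92}, following DiPerna and Lions \cite{DL}. After \cite{S10,SZ}, the perturbative theory was developed further by Duan and Yu \cite{DY}, by Jang and Strain \cite{JS} without angular cut-off, and by Bae, Jang and Yun \cite{BJY} for quantum particles. Wang \cite{W}, building on \cite{DHWY}, allowed large amplitudes under a smallness condition on the relative entropy and on an integral norm.

The closest large data results concern Newtonian equations. For fermions, Dolbeault \cite{Do} proved existence and uniqueness when the kernel is integrable over all relative velocities. In that case $F\le1$ already bounds the collision frequency, which is false under \eqref{lower}. For other kernels there are weak solutions \cite{Lions}, and unique solutions of small entropy \cite{Li}. Golding and Henderson \cite{GH} recently obtained global classical solutions of the Landau--Fermi--Dirac equation with Coulomb potential. Y.~Zhu \cite{Z} proved global well-posedness for classical hard spheres in one space dimension.

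Golding, Henderson and Silvestre \cite{GHS} showed that, for kernels of homogeneity $\gamma$, velocity decay propagates while $\sup(1+|v|)^{3+\gamma}F$ is integrable in time. They also observed that the conservation laws exclude radial self-similar hydrodynamic implosions when $\gamma<-1/3$. This is the Newtonian counterpart of $b>5/3$. In that range Theorem \ref{thmA} needs no weight and no assumption on the form of the singularity. Some restriction on the kernel is to be expected. Implosions have been constructed for very hard potentials \cite{BCG,JSW}, and those of \cite{BCG} remain bounded.

For large solutions in bounded domains, Desvillettes and Villani \cite{DV} derived rates of convergence from uniform bounds on derivatives and moments together with a lower bound; see also \cite{GMM}. Recent work on large solutions of low regularity includes \cite{HJKLP,Lee}. In Theorem \ref{thmB} the moment bounds and lower bounds are proved, and no derivatives are used. We know of no earlier result that gives the optimal whole space rate for the relativistic equation without a smallness assumption. Borrowed techniques are credited where they appear.

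In Section \ref{sec2} we prove an $L^3_p$ estimate for the gain term. In Section \ref{sec3} we combine it with the energy flux through hyperboloids to prove Theorem \ref{thmA}. Section \ref{sec4} makes the bounds uniform in time. Section \ref{sec5} gives a Lyapunov inequality for the entropy, and Section \ref{sec6} completes the proof of Theorem \ref{thmB}.

\section{Collision estimates in $L^3_p$}\label{sec2}

In this section functions depend only on the momentum. We put
\[
\beta=1-\tfrac b2\in(-1,\tfrac16),\qquad \beta_+=\max\{\beta,0\},\qquad \nu_0=(p^0)^{\beta-1}.
\]

\subsection{The collision measure}
Let $W=2s\sigma$ and
\begin{equation}\label{pi}
d\pi_p=\frac g{2\sqrt s}\,d\mu(q)\,d\omega=\delta^{(4)}(p+q-p'-q')\,d\mu(q)\,d\mu(p')\,d\mu(q').
\end{equation}
The second equality is the center of momentum reduction \cite{S11}. The integrals in \eqref{Q} are taken against $W\,d\pi_p/p^0$. Symmetrizing $\sigma$ under $\theta\mapsto\pi-\theta$ does not change $\CQ$, and we assume that this has been done. Then $W$ and $d\pi_p\,d\mu(p)$ are invariant under $p\leftrightarrow q$, under $p'\leftrightarrow q'$, and under $(p,q)\leftrightarrow(p',q')$. Since $p^0/(2q^0)\le\ang{p,q}\le2p^0q^0$, we have
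\begin{equation}\label{W}
W\lesssim s^\beta(1+g^{-2}),\qquad
s^\beta\lesssim(p^0)^\beta(q^0)^{|\beta|},\qquad
s^\beta\lesssim(q'^0)^\beta(p'^0)^{|\beta|}.
\end{equation}

We need two representations of Carleman type; compare \cite{JSY}. If $q=p'+q'-p$ as four-vectors, then $\ang{q,q}-1=2\ang{p'-p,q'-p}$ and $\ang{q,p}\ge1$. Integrating out $q$ therefore gives
\[
d\pi_p=\delta(\ang{p'-p,q'-p})\,d\mu(p')\,d\mu(q').
\]
Take polar coordinates for $q'$ about the axis $p'-p$. For $\psi\ge0$ this gives
\begin{equation}\label{lab}
\int\psi(p',q'^0)\,d\pi_p\le2\pi\int\frac{d\mu(p')}{|p-p'|}\int_1^\infty\psi(p',y)\,dy .
\end{equation}
Next let $A=\ang{p,p'}-1$ and $B=\ang{p,q'}-1$. Let $\omega_1,\omega_2$ be the directions of $p',q'$ in the rest frame of $p$. Then $d\mu(p')=\sqrt{A(A+2)}\,dA\,d\omega_1$, and likewise for $q'$. Also
\[
\ang{p'-p,q'-p}=AB-\sqrt{A(A+2)B(B+2)}\;\omega_1\cdot\omega_2 .
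\]
Hence
\begin{equation}\label{rest}
d\pi_p=\delta(\omega_1\cdot\omega_2-\tau)\,dA\,dB\,d\omega_1\,d\omega_2,\qquad
\tau=\sqrt{\frac{AB}{(A+2)(B+2)}} .
\end{equation}
In these variables $g^2=2(A+B)$ and $\sin^2(\theta/2)=A/(A+B)$.

For lower bounds we use the set of collisions
\[
\Omega=\big\{q\in\CB_2,\ \ \tfrac14(p^0+q^0)\le p'^0,q'^0\le\tfrac34(p^0+q^0)\big\}.
\]
By \eqref{post}, for each $q\in\CB_2$ it contains at least half of the directions $\omega$. So, uniformly in $p$,
\begin{equation}\label{Omega}
\pi_p(\Omega)\approx1,\qquad\text{and under \eqref{lower},}\quad W\gtrsim(p^0)^\beta\ge1/p^0\ \text{ on }\Omega .
\end{equation}

\subsection{Pointwise bounds}

\begin{lemma}\label{L2}
For $R\ge2$ we have
\[
\int_{p^0+q^0\le R}(1+W)\big(|f_*|+|f'|+|f'_*|\big)\,d\pi_p\lesssim R^C\,|f\ind_{\CB_R}|_2 .
\]
\end{lemma}

\begin{proof}
On the domain of integration $A+B\le2R^2$ and $1+W\lesssim R(1+g^{-2})$. For $f_*$ use \eqref{pi}, and note that $|g^{-1}\ind_{g\le1}|_2$ is finite and independent of $p$. For $f'$ use \eqref{rest} and $g^{-2}\le A^{-1/8}B^{-7/8}$. Integration in $B$ and $\omega_2$ leaves $R^C\iint(1+A^{-1/8})|f'|\,dA\,d\omega_1$. The Cauchy--Schwarz inequality applies because $A^{-1/4}A^{-1/2}$ is integrable at zero. The term $f'_*$ is symmetric.
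\end{proof}

For $f,h\ge0$ define
\[
\CG(f,h)(p)=\int_{p'^0\le q'^0}Wf(p')h(q')\,d\pi_p,\qquad
Y_\rho(f)=\sum_{U\ge\rho}U^{4/3+|\beta|}|f_U|_3 .
\]
Thus $p^0Q_+\le2\CG(F,F)$. The factor $1/k$ in the next lemma is the classical gain from Carleman's theory \cite{Car}.

\begin{lemma}\label{Linf}
For $f\ge0$ and $k\ge4$ we have
\[
\int Wf_*\,d\pi_p\le C(p^0)^\beta Y_0(f),\qquad
\CG(f,w_{-k})\le(p^0)^{\beta-k}\Big(\frac CkY_0(f)+C_kY_{p^0/k}(f)\Big),
\]
where $C$ does not depend on $k$.
\end{lemma}

\begin{proof}
The first bound follows from \eqref{pi}, \eqref{W} and H\"older's inequality. H\"older's inequality, used separately for $p^0\ge2U$ and for $p^0<2U$, also gives
\begin{equation}\label{riesz}
\int_{\CA_U}\frac{p^0}{|p-p'|}f(p')\,d\mu(p')\lesssim U^{4/3}|f_U|_3 .
\end{equation}
In $\CG$ we have $q'^0\ge\max\{p^0/2,\,p^0-p'^0\}$ and
\[
W\lesssim(q'^0)^\beta(p'^0)^{|\beta|}+g^{-2}\ind_{g\le1}.
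\]
For the first part of $W$ apply \eqref{lab} and \eqref{riesz}. The integral of $y^{\beta-k}$ is at most $Ck^{-1}(p^0)^{\beta+1-k}$ if $p'^0\le p^0/k$, and at most $C_k(p^0)^{\beta+1-k}$ otherwise.

If $g\le1$, then $A\le1/2$. So $p'$ lies in a set of bounded $\mu$-measure, on which $p^0/3\le p'^0\le3p^0$. The computation of Lemma \ref{L2} bounds this part by $C_kw_{-k}$ times the $L^2(d\mu)$ norm of $f$ on that set. This norm is at most $C(p^0)^\beta Y_{p^0/k}(f)$.
\end{proof}

Since $Y_0(w_{-k})<\infty$, we obtain in particular
\begin{equation}\label{algebra}
\frac1{p^0}\int W\big\{w_{-k}(p')w_{-k}(q')+w_{-k}(p)w_{-k}(q)\big\}\,d\pi_p\le C_k\nu_0w_{-k},\qquad k\ge4 .
\end{equation}

\subsection{The bilinear estimate}
The next estimate is the main tool of the paper. It measures one factor of the gain term in the norm
\[
[f]_p=\Big(\int|f(u)|^3\ang{p,u}\,d\mu(u)\Big)^{1/3},
\]
whose weight is the one that appears in the flux through a hyperboloid.

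\begin{proposition}\label{bilinear}
Let $U\le R$. Let $0\le f,h\le M$ be supported in $\CA_U$ and $\CA_R$ respectively. Then $\CG(f,h)=0$ unless $p^0\le2R$. For all $\ep,n>0$ we have
\begin{align}
\CG(f,h)(p)&\lesssim U^{|\beta|+1/3}R^{\beta+1/3+\ep}(p^0)^{-2/3}\,[f]_p\,|h|_3+R^{-n},\label{bilA}\\
\CG(f,h)(p)&\lesssim U^3R^{\beta+\ep}(p^0)^{-1/2}\,[h]_p+R^{-n},\label{bilB}
\end{align}
with constants that depend on $M$, $\ep$ and $n$.
\end{proposition}

\begin{proof}
The first claim is conservation of energy. We may therefore assume $A,B\le4R^2$ in \eqref{rest}. By \eqref{W},
\[
W\lesssim R^\beta U^{|\beta|}(1+1/A)^{1/2}(1+1/B)^{1/2}.
\]
So the region $\min\{A,B\}\le R^{-n'}$ contributes $O(R^{-n})$ if $n'$ is large. Let $f_A$ be the $L^3(d\omega_1)$ norm of $f$ at fixed $A$, and define $h_B$ in the same way. We have $[f]_p^3\approx\int f_A^3A^{1/2}(A+1)^{3/2}dA$. H\"older's inequality gives
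\begin{equation}\label{radial}
\int_{R^{-n'}}^{4R^2}(1+1/A)^{1/2}f_A\,dA\lesssim[f]_p\Big(\int_{R^{-n'}}^{4R^2}\frac{dA}A\Big)^{2/3}\lesssim R^{\ep/2}[f]_p .
\end{equation}

It remains to estimate the angular integral
\[
I(A,B)=\iint f(p')h(q')\,\delta(\omega_1\cdot\omega_2-\tau)\,d\omega_1\,d\omega_2 .
\]
In the rest frame of $p$, the four-vector $(1,0,0,0)$ becomes $(p^0,|p|e)$ for a unit vector $e$. Therefore
\[
p'^0=(A+1)p^0-\sqrt{A(A+2)}\,|p|\,\omega_1\cdot e\ge\tfrac14(A+1)\,p^0\,|\omega_1-e|^2 .
\]
So $\omega_1$ and $\omega_2$ lie in caps $\mathcal C_1$ and $\mathcal C_2$ whose radii satisfy
\[
r_1^2\lesssim\frac U{p^0(A+2)},\qquad r_2^2\lesssim\frac R{p^0(B+2)} .
\]
When one direction is fixed, the delta function is the angular measure on a circle of radius $r$, where
\[
r^2=1-\tau^2=\frac{2(A+B+2)}{(A+2)(B+2)} .
\]
The part of such a circle inside $\mathcal C_i$ has measure at most $\kappa_i=C\min\{1,r_i/r\}$. Apply H\"older's inequality to $f\cdot h\cdot1$ on $\mathcal C_1\times\mathcal C_2$. This gives
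\begin{equation}\label{angular}
I\lesssim(\kappa_2f_A^3)^{1/3}(\kappa_1h_B^3)^{1/3}(\kappa_2r_1^2)^{1/3}
\lesssim\kappa_1^{1/3}\Big(\frac{UR}{(p^0)^2(A+B+2)}\Big)^{1/3}f_Ah_B .
\end{equation}

For \eqref{bilA}, use $\kappa_1\lesssim1$ and $A+B+2\ge B+1$. Then apply \eqref{radial} to $f$ and to $\ang{p,\cdot}^{-1/3}h$.

For \eqref{bilB}, use $\kappa_1\lesssim(U/p^0)^{1/2}$ and $A+B+2\ge\ang{p',q'}\ge R/(4U)$. Then $I\lesssim(U/p^0)^{5/6}f_Ah_B$. Apply \eqref{radial} to $f$ and to $h$, and note that $[f]_p\lesssim U(p^0)^{1/3}$.
\end{proof}

\section{Bounds in $L^\infty_xL^3_p$ and global existence}\label{sec3}

The backward characteristics from a point $X$, stopped at proper time $\la$, fill a spacelike hyperboloid. A conservation law controls the flux through it. This takes the place of the change of variables $p\mapsto x-\hat pt$ used in the perturbative theory \cite{S10,W}, whose Jacobian degenerates at high energy.

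\begin{lemma}\label{flux}
Let $e(t,x,u)\ge0$ be continuous. Suppose that $j^0=\int e\,du$ and $j=\int\hat u\,e\,du$ are continuous, and that $\partial_tj^0+\nabla_x\cdot j\le0$ in distributions. Then
\[
\iint e(X-\la p,u)\ang{p,u}\,d\mu(u)\,d\mu(p)\le\la^{-3}\int_{|y-x|\le t}j^0(0,y)\,dy .
\]
\end{lemma}

\begin{proof}
After mollifying, apply the divergence theorem on the region
\[
\big\{(t',y):0\le t'\le t-\sqrt{\la^2+|y-x|^2}\big\}.
\]
On its upper boundary put $y=x-\la p$. The flux there is $\int(j^0-\hat p\cdot j)\la^3dp$, which is $\la^3$ times the left side of the claim.
\end{proof}

From now on we fix $\ep>0$ such that
\begin{equation}\label{eps}
2\beta_++4\ep<1/3 .
\end{equation}
This is possible exactly because $b>5/3$. For a solution with $0\le F\le M$ on $[0,T]$ we define
\[
a_N=\sup_{t\le T,\,x}|F_N(t,x)|_3,\qquad M_N=\sup_{t\le T,\,x,\,p}F_N .
\]
We also define
\[
\CI(f,h)(X,p)=\min\Big\{M,\int_0^{t/p^0}\CG(f,h)(X-\la p,p)\,d\la\Big\},\qquad J_1=e^{1-\alpha-\vartheta p^0/2}.
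\]

\begin{proposition}\label{key}
Let $0\le G\le F$, and suppose that for all $t\le T$, all $x$ and all $\la>0$,
\begin{equation}\label{Gflux}
\iint u^0G(X-\la p,u)\ang{p,u}\,d\mu(u)\,d\mu(p)\le E\la^{-3}.
\end{equation}
Then for every $n$, and at every such $X$,
\begin{align}
|\CI(G,F)_N|_3&\lesssim\sum_{R\ge N/4}R^{-\ep}(R/N)^{2/3}a_R+N^{-n},\label{keyA}\\
|\CI(J_1,G)_N|_3&\lesssim N^{-1/2}\sum_{R\ge N/4}R^{\beta-1/3+\ep}M_R^{2/3}+N^{-n}.\label{keyB}
\end{align}
The constants depend on $M$, $E$ and $n$, but not otherwise on $T$.
\end{proposition}

\begin{proof}
The map $y\mapsto\min\{M,y\}$ is subadditive. So we may split the two arguments into dyadic pieces with $U\le R$ and $R\ge N/4$, and we may split the $\la$-integral. Let $n'$ be large.

For $\la\le R^{-n'}$ we use $\CG\lesssim R^C$. For $\la\ge R^{n'}$ we use Lemma \ref{L2}, which gives $\CG\lesssim R^C|G|_2$. By \eqref{Gflux} and Minkowski's inequality, the integral over this second range has $L^2(d\mu)$ norm $O(R^{C-n'/2})$. Now $|\min\{M,v\}|_3\le M^{1/3}|v|_2^{2/3}$. Hence both ranges contribute $O(R^{-n-1})$ if $n'$ is large enough.

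In the remaining range $\int d\la/\la\lesssim\log R$. By \eqref{Gflux}, for every dyadic $U$,
\[
\Big(\int[G_U(X-\la p)]_p^3\,d\mu(p)\Big)^{1/3}\lesssim M_U^{2/3}U^{-1/3}\la^{-1}.
\]
Apply Minkowski's inequality and \eqref{bilA}. The pair $(G_U,F_R)$ contributes at most
\[
CR^{2\beta_++1/3+\ep}(\log R)\,N^{-2/3}a_R+CR^{-n-1}.
\]
The sum over $U$ costs one more logarithm, and \eqref{keyA} follows from \eqref{eps}. In the same way, apply \eqref{bilB} with $\ep/2$. The pair $((J_1)_U,G_R)$ contributes at most
\[
Ce^{-cU}N^{-1/2}R^{\beta-1/3+\ep}M_R^{2/3}+CR^{-n-1}.
\]
This gives \eqref{keyB}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
{\bf Step 1. Local theory.} By \eqref{algebra}, $\CQ$ is Lipschitz on bounded sets for the norm $\|\cdot\|_k$, and $Q_\pm$ are bounded on such sets. It preserves continuity, by dominated convergence in \eqref{rest}, where $W$ depends only on $A$ and $B$. The contraction mapping principle gives a unique maximal solution. It depends continuously on $F_0$, and it continues as long as $\|F(t)\|_k$ is bounded.

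To obtain the sign conditions we follow \cite{Do}. Solve the equation with $\CQ(\bar F)$ in place of $\CQ(F)$, where $\bar F$ is the point of $\{y\ge0:\hbar y\le1\}$ nearest to $F$. We have $\CQ(\bar F)\ge0$ where $F\le0$, and $\CQ(\bar F)\le0$ where $\hbar F\ge1$. So $F=\bar F$ along every characteristic.

{\bf Step 2. Continuation.} Suppose that $T_*<\infty$ and $F\le M$, and let $T<T_*$. Since $k>4$, the energy density $e=u^0F$ satisfies the hypotheses of Lemma \ref{flux}. So \eqref{Gflux} holds with $G=F$ and $E=CT_*^3\|F_0\|_k$. By \eqref{mild},
\[
F\le\|F_0\|_kw_{-k}+2\CI(F,F).
\]
The quantity $Z=\sup_NN^{k-2/3}a_N$ is finite, and \eqref{keyA} gives
\[
N^{k-2/3}a_N\le C+CN^{-\ep}Z .
\]
We use this when $CN^{-\ep}\le1/2$. For the remaining $N$ we use $a_N\lesssim MN^{2/3}$. It follows that $Z$ is bounded independently of $T$, and hence so is $Y_0(F)$. Lemma \ref{Linf} now gives $Q_+\le C\|F(t)\|_kw_{-k}$. By Gronwall's inequality $\|F(t)\|_k$ is bounded on $[0,T_*)$, which is a contradiction.
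\end{proof}

\section{Uniform in time bounds in $L^\infty_pL^\infty_x$}\label{sec4}

For the rest of the paper we assume the hypotheses of Theorem \ref{thmB}. We fix $M$ with $F\le M$ and put $f=F-J$. Constants may depend on $F_0$ and $M$. They do not depend on time unless this is indicated.

\begin{theorem}\label{uniform}
For every $k$ we have $\sup_{t\ge0}\|F(t)\|_k<\infty$. There are $T_1,c_0>0$ such that
\[
Q_-\ge c_0\nu_0\quad\text{and}\quad1-\hbar F\ge c_0\qquad\text{for }t\ge T_1 .
\]
For every $R$ there is $c>0$ such that $F\ge c$ on $\R^3_x\times\CB_R$ for all large $t$.
\end{theorem}

The difficulty is that the upper and lower bounds depend on each other. We first obtain a weak upper bound that needs no damping. It gives a lower bound on $Q_-$, and the resulting damping then improves the upper bound.

\subsection{Entropy flux}
By Theorem \ref{thmA} and uniqueness, $F$ is global and $\|F(t)\|_k$ is locally bounded for every $k$. Since $\CQ(J)=0$, Gronwall's inequality in backward light cones gives
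\begin{equation}\label{qual}
|f(t,x,p)|\le C_{k,T}(1+|x|)^{-4}w_{-k},\qquad t\le T .
\end{equation}
Write $\mathsf a=F'F'_*(1-\hbar F)(1-\hbar F_*)$ and $\mathsf b=FF_*(1-\hbar F')(1-\hbar F'_*)$, and set
\[
d(t,x)=\frac14\iint W(\mathsf a-\mathsf b)\log\frac{\mathsf a}{\mathsf b}\,d\pi_p\,d\mu(p),\qquad D(t)=\int d(t,x)\,dx .
\]
Then
\begin{equation}\label{Hthm}
\partial_t\int\hh\,dp+\nabla_x\cdot\int\hat p\,\hh\,dp\le-d,\qquad \CH'\le-D .
\end{equation}
To justify this on $[0,T]$, replace $F_0$ by $(1-\delta)F_0+\delta J$. The new solution satisfies $F\ge cJ$ and $1-\hbar F\ge c$, because $Q_\pm$ are bounded. The usual computation is then valid, and it gives equality. Now let $\delta\to0$, using continuous dependence and Fatou's lemma.

We have $(\sqrt y-1)^2\le\varphi(y)\lesssim(1+\log_+y)(\sqrt y-1)^2$ and $\varphi(y)\le(y-1)^2$. Since $F\le M$, it follows that
\begin{equation}\label{hbounds}
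f^2\lesssim(\sqrt F-\sqrt J)^2\le\hh\lesssim p^0(\sqrt F-\sqrt J)^2 .
\end{equation}
In particular $\CH(0)<\infty$. As in \cite{Guo,Z}, the entropy also controls the part of $F$ that lies far above $J$. Set
\[
G=(F-J_1)_+,\qquad\tilde F=F-G=\min\{F,J_1\}.
\]
Where $F\ge J_1$ we have $\hh\ge F(\log(F/J)-1)\ge\vartheta p^0F/2$. We apply Lemma \ref{flux} to $e=\hh$. This shows that \eqref{Gflux} holds for all times with one constant $E$, and that
\begin{equation}\label{fflux}
\int|f(X-\la p)|_2^2\,d\mu(p)\lesssim\CH(0)\,\la^{-3}.
\end{equation}

\subsection{An upper bound without damping}
Let $\kappa_0=5/6-\beta-\ep$. By \eqref{eps}, $\kappa_0>2/3$.

\begin{lemma}\label{step1}
Let $\gamma\ge0$. If $M_N\lesssim N^{-\gamma}$ uniformly in $T$, then $a_N\lesssim N^{-\kappa_0-2\gamma/3}$ uniformly in $T$. In particular $a_N\lesssim N^{-\kappa_0}$.
\end{lemma}

\begin{proof}
We have $F'F'_*=\tilde F'\tilde F'_*+\tilde F'G'_*+G'F'_*$. So where $F(p)>J(p)$,
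\[
p^0\CQ(F)\le2\CG(G,F)+2\CG(J_1,G)+\mathcal R,
\]
with
\[
\mathcal R=\int W\Big[(1-\hbar J)\tilde F'\tilde F'_*(1-\hbar F_*)-JF_*(1-\hbar F')(1-\hbar F'_*)\Big]_+d\pi_p .
\]
Integrate the equation for $f_+$ along characteristics. This gives
\begin{equation}\label{split}
F\le C_nw_{-n}+2\CI(G,F)+2\CI(J_1,G)+\min\Big\{M,\int_0^{t/p^0}\mathcal R(X-\la p,p)\,d\la\Big\}.
\end{equation}

The bracket in $\mathcal R$ is at most $J_1(p)J_1(q)$. It vanishes when $F=J$, so it is also $O(|f_*|+|f'|+|f'_*|)$. Hence $\mathcal R\lesssim e^{-cp^0}$, and Lemma \ref{L2} gives $\mathcal R\lesssim\rho^C|f|_2+e^{-c\rho}$ for all $\rho\ge2$. For large $\la$ we take $\rho$ to be a small power of $\la$ and use \eqref{fflux}. Then
\[
\int_{\CA_N}\mathcal R(X-\la p,p)\,d\mu(p)\lesssim\min\{e^{-cN},N^2\la^{-5/4}\}.
\]
So the last term of \eqref{split} is $O(e^{-cN})$ in $L^1(\CA_N,d\mu)$. Since it is bounded, the same holds in $L^3$.

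Put $\kappa=\kappa_0+2\gamma/3$ and $Z=\sup_NN^\kappa a_N<\infty$. Proposition \ref{key} gives $N^\kappa a_N\le C+CN^{-\ep}Z$. We conclude as in the proof of Theorem \ref{thmA}.
\end{proof}

\subsection{Lower bounds}

\begin{lemma}\label{seed}
Let $R\ge2$ and $\delta>0$. There are $\Lambda,c>0$ with the following property. For each $X$ with $t\ge R(\Lambda+1)$, and for all $p\in\CB_R$ outside a set of $\mu$-measure at most $\delta$,
\[
F(X,p)\ge ce^{-\ell_-(p)},\qquad1-\hbar F(X,p)\ge ce^{-\ell_+(p)} .
\]
Here $\ell_\pm(p)=\int_0^{\Lambda+1}p^0Q_\pm(X-\la p,p)\,d\la$.
\end{lemma}

\begin{proof}
Restrict the integrals $p^0Q_\pm$ to $\Omega$. For $F=J$ they are at least $2c_R>0$ on $\CB_R$, by \eqref{Omega}. Lemma \ref{L2} then gives $p^0Q_\pm\ge2c_R-C_R|f|_2$. Take $\Lambda$ large, and use \eqref{fflux} and Chebyshev's inequality. Outside a set of measure $\delta$ we obtain
\[
\int_\Lambda^{\Lambda+1}p^0Q_\pm(X-\la p,p)\,d\la\ge c_R .
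\]
For such a $p$ we integrate \eqref{RB} along the characteristic, treating $Q_-$ as damping. If $\hbar F\ge1/2$ for some $\la\in[\Lambda,\Lambda+1]$, then $F(X,p)\ge\frac12e^{-\ell_-}$. Otherwise $F(X,p)\ge\frac12c_Re^{-\ell_-}$. When $\hbar=1$, the function $1-F$ solves the same equation with $Q_+$ and $Q_-$ exchanged.
\end{proof}

\begin{lemma}\label{damp}
There are $T_0,N_0,c>0$ such that $Q_-\ge c\nu_0$ for $t\ge T_0$ and $p^0\ge N_0$.
\end{lemma}

\begin{proof}
For $p\in\CB_2$, \eqref{pi} and \eqref{W} give $p^0Q_-\lesssim1+\sum_UU^{\beta_+}|G_U|_1$. Lemma \ref{step1} gives $|G_U|_1\lesssim U^{4/3}a_U\lesssim U^{2/3}$. Also $u^0\ang{p,u}\gtrsim U^2$ for $u\in\CA_U$. So by \eqref{Gflux},
\[
\int_0^\infty\!\!\int_{\CB_2}|G_U(X-\la p)|_1\,d\mu(p)\,d\la\lesssim\int_0^\infty\min\{U^{2/3},U^{-2}\la^{-3}\}\,d\la\lesssim U^{-2/9}.
\]
Since $\beta_+<2/9$, we get $\int_{\CB_2}\ell_-\,d\mu\lesssim1+\Lambda$. Apply Lemma \ref{seed} with $R=2$ and $\delta=\mu(\CB_2)/2$, and then Chebyshev's inequality. For some $T_0$ this gives
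\[
\int_{\CB_2}F(t,x,q)\,d\mu(q)\ge c\qquad\text{for all }t\ge T_0\text{ and all }x .
\]

Now let $p^0$ be large and $q\in\CB_2$. Then $W\approx(p^0)^\beta$ and $g\approx\sqrt s$. Therefore
\[
Q_-\gtrsim\nu_0\int_{q\in\CB_2}\big(F_*-MF'-MF'_*\big)\,d\pi_p .
\]
The integral of $F_*$ is at least $c$. Given $p'$, the energy $q'^0$ lies in an interval of length one. So \eqref{lab} and \eqref{riesz} bound the other two integrals by
\[
\frac C{p^0}\sum_{U\le4p^0}U^{4/3}a_U\lesssim(p^0)^{-1/3}.
\]
They are negligible for large $p^0$.
\end{proof}

\subsection{Proof of Theorem \ref{uniform}}
For $p^0\ge N_0$, Lemma \ref{damp} and Duhamel's formula give
\begin{equation}\label{duh}
\sup_{t\le T,\,x}F(t,x,p)\le C_kw_{-k}+C(p^0)^{-\beta}\sup_{t\le T,\,x}\CG(F,F)(t,x,p),
\end{equation}
where $C$ is independent of $k$ and $T$.

Suppose that $a_N\lesssim N^{-\kappa}$ for some $\kappa\ge\kappa_0$, and let $p\in\CA_N$. We use \eqref{bilA} with $[F_U]_p\lesssim(NU)^{1/3}a_U$. This gives
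\[
\CG(F,F)\lesssim N^{-1/3}\sum_{R\ge N/4}R^{\beta+1/3+\ep-\kappa}\sum_{U\le R}U^{|\beta|+2/3-\kappa_0}+N^{-n}.
\]
The inner exponent is $2\beta_+-1/6+\ep$. By \eqref{eps} the inner sum is $O(R^{1/6-\ep})$. The outer sum then converges, because $\kappa>2/3>\beta+1/2$. So \eqref{duh} gives $M_N\lesssim N^{1/6-\kappa}$. By Lemma \ref{step1} we may replace $\kappa$ by $\kappa_0+\frac23(\kappa-\frac16)$. The iterates of this map converge to
\[
\tfrac{13}6-3\beta-3\ep>\tfrac43+|\beta| .
\]
After finitely many steps we conclude that $\sup_{t,x}Y_\rho(F)$ is finite, and that it tends to zero as $\rho\to\infty$.

Now \eqref{duh} and Lemma \ref{Linf} give, for $t\le T$ and $p^0\ge N_0$,
\[
w_kF\le C_k+\Big(\frac Ck+C_k\sup_{t,x}Y_{p^0/k}(F)\Big)\sup_{t\le T}\|F(t)\|_k .
\]
The bracket is at most $1/2$ if we take first $k$ and then $p^0$ large. For the remaining $p$ we use $F\le M$. So $\sup_t\|F(t)\|_k<\infty$ for all $k$, and $Q_\pm$ are uniformly bounded.

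Finally fix $R$, and apply Lemma \ref{seed} on $\CB_{R+2}$. For large $t$ we get $F\ge c_\delta$ and $1-\hbar F\ge c_\delta$ outside a set of measure $\delta$. Apply Lemma \ref{L2} to the indicator function of that set. For $p\in\CB_R$, the collisions in $\Omega$ with $q$, $p'$ or $q'$ in the set have $\pi_p$-measure at most $C_R\sqrt\delta$. For small $\delta$, \eqref{Omega} then gives $Q_\pm\ge c$ on all of $\CB_R$. We integrate over one more unit of time, as in Lemma \ref{seed}, and obtain $F\ge c$ and $1-\hbar F\ge c$ on $\CB_R$. Lemma \ref{damp} and the decay of $F$ in $p$ cover the large momenta. \qed

\section{Entropy decay theory in $L^2_pL^2_x$}\label{sec5}

The function $f$ is not known to be small, so we cannot linearize. Instead we use the entropy variable
\[
\Psi=\log\frac F{1-\hbar F}-\log\frac J{1-\hbar J}.
\]
On bounded sets of momenta it solves a linear problem whose errors are controlled by $D$. This makes a linear hypocoercivity argument available for large solutions.

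\begin{theorem}\label{lyap}
There are constants $R_0,\varrho,T_2$ and a function $\CE(t)\approx\CH(t)$ such that, for $t\ge T_2$ and in the sense of distributions,
\[
\frac d{dt}\big(t^2\CE\big)\lesssim t^{-1/2}\Big(1+\sup_{|\xi|\le\varrho/\sqrt t}\|\hat\Psi(t,\xi)\|^2_{L^2(\CB_{R_0})}\Big).
\]
\end{theorem}

\subsection{Coercivity}
Let $\CN=\operatorname{span}\{1,p_1,p_2,p_3,p^0\}$, and write $\Delta\chi=\chi'+\chi'_*-\chi-\chi_*$.

\begin{lemma}\label{rigid}
For $R\ge6$ and $\chi\in L^2(\CB_R)$ we have
\[
\operatorname{dist}_{L^2(\CB_R)}(\chi,\CN)^2\le C_R\iint_{p,q,p',q'\in\CB_R}|\Delta\chi|^2\,d\pi_p\,d\mu(p).
\]
\end{lemma}

\begin{proof}
By symmetry, the integral is the quadratic form on $L^2(\CB_R,d\mu)$ of a multiplication operator plus an integral operator. The multiplier is bounded below, because the collisions in $\Omega$ stay in $\CB_R$. The integral operator is Hilbert--Schmidt, by Lemma \ref{L2}. So the form is coercive on the orthogonal complement of its null space, and it remains to identify that space.

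Suppose that the form vanishes at $\chi$. Then on $\CB_R\times\CB_R$ the sum $\chi(p)+\chi(q)$ agrees almost everywhere with a function of $(p+q,p^0+q^0)$. The vector fields $(\hat p-\hat q)\times(\nabla_p-\nabla_q)$ preserve these quantities, so they annihilate the sum in distributions. Regard $V=\nabla\chi$ as a distribution in the variable $v=\hat p$. Then
\[
(v-v_*)\times\big(V(v)-V(v_*)\big)=0 .
\]
Test in $v_*$ against a function with integral zero and first moment $e_j$, the $j$th coordinate vector. This shows that $e_j\times V$ is affine for each $j$. So $V=V_0+\mathsf Mv$ for a matrix $\mathsf M$. Then $z\times\mathsf Mz=0$ for all $z$, so $\mathsf M$ is scalar. Hence $\chi\in\CN$.
\end{proof}

\begin{lemma}\label{tail}
There is $R_0\ge6$ such that, for all large $t$, all $x$, all $\rho\ge R_0$ and all $n$,
\[
\int\hh\,dp\lesssim\|\Psi\|^2_{L^2(\CB_{R_0})}+\rho^3d+C_n\rho^{-n}.
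\]
\end{lemma}

\begin{proof}
Let $\phi=\sqrt{F/(1-\hbar F)}$. Define $\phi_J$ in the same way from $J$, and put $\psi=\phi-\phi_J$. Then $\hh\lesssim p^0\psi^2$ by \eqref{hbounds}. By Theorem \ref{uniform},
\[
d\gtrsim\iint W(\phi\phi_*-\phi'\phi'_*)^2\,d\pi_p\,d\mu(p).
\]
We use the identity
\[
\psi\,\phi_*=(\phi\phi_*-\phi'\phi'_*)+\psi'\phi'_*+\phi_J'\psi'_*-\phi_J\psi_* .
\]
On $\Omega$ we have $\phi_*\ge c$. The factors $\phi'_*$, $\phi_J'$ and $\phi_J$ are $O((p^0+q^0)^{-3})$ there. Square the identity and average it over $\Omega$, using \eqref{Omega}:
\[
\psi^2\lesssim p^0\!\int W(\phi\phi_*-\phi'\phi'_*)^2d\pi_p+\int(p^0+q^0)^{-6}\big(\psi_*^2+(\psi')^2+(\psi'_*)^2\big)\,d\pi_p .
\]
Multiply by $p^0$ and integrate over $R_0\le p^0\le\rho$. Use the symmetries of the collision measure in the last term, and use the rapid decay of $\psi$ for $p^0>\rho$. This gives
\[
\int_{p^0\ge R_0}p^0\psi^2dp\le C\rho^3d+CR_0^{-1}\int\psi^2dp+C_n\rho^{-n},
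\]
with $C$ independent of $R_0$. Fix $R_0$ large and absorb. On $\CB_{R_0}$ we have $|\psi|\approx|\Psi|$ for large $t$, by Theorem \ref{uniform}.
\end{proof}

\subsection{Proof of the Lyapunov inequality}
In this subsection $\|\cdot\|$ and $(\cdot,\cdot)$ refer to $L^2(\CB_{R_0},dp)$, and $\Pi$ is the orthogonal projection onto $\CN$. Let $t$ be large. On $\CB_{R_0}$ we have $|\Psi|\approx|f|$ and
\[
\partial_t\Psi+\hat p\cdot\nabla_x\Psi=S,\qquad S=\frac{\CQ(F)}{F(1-\hbar F)} .
\]
The Cauchy--Schwarz inequality gives $\|S\|^2\lesssim d$. For collisions inside $\CB_{R_0}$ we have $\mathsf a,\mathsf b\approx1$ and $\log(\mathsf a/\mathsf b)=\Delta\Psi$. So Lemma \ref{rigid} gives
\begin{equation}\label{errors}
\|S\|^2+\|(\FI-\Pi)\Psi\|^2\lesssim d .
\end{equation}

We now construct a compensating function in the sense of Kawashima \cite{K}; compare \cite{GS95,SZ}. For $e=\xi/|\xi|$ let $V$ be multiplication by $e\cdot\hat p$. Let $\Pi_0$ be the orthogonal projection onto the span of $p^0$. For $\chi\in\CN$,
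\[
([\Pi,V]V\chi,\chi)=\|(\FI-\Pi)V\chi\|^2 .
\]
Separating even and odd parts in $p$ shows that this vanishes only on multiples of $p^0$. For $\chi=p^0$ we have $([\Pi_0,V]V\chi,\chi)=\|e\cdot p\|^2>0$. Let $\Sigma=[\Pi+\delta\Pi_0,V]$ with $\delta>0$ small. This operator is skew-adjoint, and $\operatorname{Re}(\Sigma V\chi,\chi)$ is positive definite on $\CN$. Hence
\[
\operatorname{Re}(\Sigma V\chi,\chi)\ge c\|\chi\|^2-C\|(\FI-\Pi)\chi\|^2\qquad\text{for all }\chi .
\]
By rotation invariance the constants do not depend on $e$. Set
\[
I(t)=\int\frac{|\xi|}{1+|\xi|^2}\,(i\Sigma\hat\Psi,\hat\Psi)\,d\xi,\qquad
D_1(t)=\int\frac{|\xi|^2}{1+|\xi|^2}\|\hat\Psi\|^2d\xi .
\]
We have $\partial_t\hat\Psi+i|\xi|V\hat\Psi=\hat S$. So \eqref{errors} gives $I'\ge cD_1-CD$. Also $|I|\lesssim\CH$ by \eqref{hbounds}. For small $\delta'>0$, the function $\CE=\CH-\delta'I$ therefore satisfies
\begin{equation}\label{Eprime}
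\CE\approx\CH,\qquad\CE'\le-c(D+D_1).
\end{equation}

We finish with Schonbek's Fourier splitting \cite{Sch}. Apply \eqref{Hthm} outside an outgoing light cone, and use \eqref{data}. This shows that the entropy in $|x|\ge2t^2$ is $O(t^{-2})$. In $|x|\le2t^2$ we use Lemma \ref{tail} with $\rho=t^{1/6}$ and $n$ large. We then split the frequencies at $|\xi|=\varrho/\sqrt t$. The result is
\[
\CE\le C\big(t^{1/2}+t\varrho^{-2}\big)(D+D_1)+C_\varrho\,t^{-3/2}\Big(1+\sup_{|\xi|\le\varrho/\sqrt t}\|\hat\Psi\|^2\Big).
\]
Choose $\varrho$ and then $T_2$ so large that $2C(t^{-1/2}+\varrho^{-2})\le c$ for $t\ge T_2$. Together with \eqref{Eprime}, this proves Theorem \ref{lyap}. \qed

\section{Nonlinear decay theory in $L^\infty_p(L^2_x\cap L^\infty_x)$}\label{sec6}

It remains to bound the low frequencies in Theorem \ref{lyap}, and to pass from the entropy to weighted norms.

\subsection{Weighted estimates}
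Let $\nu=Q_-+\hbar Q_+$ and $\Theta(p)=J(p)+\sup_{t,x}F(t,x,p)$. By Theorem \ref{uniform}, $\Theta$ decays faster than any power. We have $\CQ(F)+\nu f=(1-\hbar J)Q_+-JQ_-$, and the integrand on the right vanishes when $F=J$. Therefore
\begin{equation}\label{major}
|\partial_tf+\hat p\cdot\nabla_xf+\nu f|\le\CK|f|,
\end{equation}
where
\[
\CK h=\frac1{p^0}\int W\big\{\Theta'h'_*+\Theta'_*h'+\Theta h_*+(\Theta\Theta_*+\Theta'\Theta'_*)(h_*+h'+h'_*)\big\}\,d\pi_p .
\]
Split $\CK=\CK_R+\CK^R$ according to whether $p^0+q^0\le R$ or $p^0+q^0>R$. For $0\le a\le2$ define
\[
\varpi_a(t,p)=w_{-k}(1+\nu_0t)^{-a},\qquad\text{so that}\qquad w_{-k}\le(1+t)^a\varpi_a\le w_{4-k}.
\]
Rescaling time by $\nu_0$ shows that
\begin{equation}\label{conv}
e^{-c_0\nu_0t}w_{-k}+\int_0^te^{-c_0\nu_0(t-t')}\nu_0\,\varpi_a(t')\,dt'\le C\varpi_a(t),
\end{equation}
where $C$ depends only on $c_0$.

\begin{lemma}\label{small}
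Let $\eta>0$ and $0\le a\le2$. If $k$ is large and $R\ge R(k,a,\eta)$, then $\CK^R\varpi_a\le\eta\,\nu_0\varpi_a$. Also, for $k\ge4$, $\CK^Rw_{-k}\to0$ locally uniformly in $p$ as $R\to\infty$.
\end{lemma}

\begin{proof}
For $h=w_{-k}$ the braces in $\CK$ are $O(w_{-k}(q))$. So the second claim follows from the first bound in Lemma \ref{Linf}.

The first two terms of $p^0\CK w_{-k}$ are at most $2\CG(\Theta,w_{-k})+C_k\CG(w_{-k},w_{-k-1})$. The other terms decay rapidly in $p$. Lemma \ref{Linf} therefore gives
\[
\CK w_{-k}\le\big(C/k+o(1)\big)\nu_0w_{-k}\qquad\text{as }p^0\to\infty .
\]
Combining this with the second claim, we get $\CK^Rw_{-k}\le\frac\eta4\nu_0w_{-k}$ for all $p$, if $k$ and then $R$ are large. We apply this to both functions in $\min\{w_{-k},t^{-a}w_{-k+ab/2}\}$. That minimum lies between $\varpi_a$ and $4\varpi_a$.
\end{proof}

As in \cite{SZ}, we take the $L^r_x$ norm inside Duhamel's formula by Minkowski's inequality.

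\begin{lemma}\label{slave}
Let $r\in\{2,\infty\}$ and $0\le a\le2$. For every large $k$ there is $R$ such that, uniformly in $T$,
\[
\sup_{t\le T,\,p}\frac{\|f(t,\cdot,p)\|_{L^r_x}}{\varpi_a(t,p)}\lesssim1+\sup_{t\le T}\,(1+t)^a\|f(t)\|_{L^r_xL^2(\CB_R)} .
\]
\end{lemma}

\begin{proof}
The left side is finite, by \eqref{qual}. Along characteristics, Theorem \ref{uniform} gives
\[
\exp\Big(-\int_{t'}^t\nu\Big)\le e^{c_0T_1}e^{-c_0\nu_0(t-t')} .
\]
Apply Duhamel's formula to \eqref{major} and use \eqref{conv}. By Lemma \ref{small}, the term with $\CK^R$ is at most half of the left side. By Lemma \ref{L2}, $\CK_R|f|\lesssim\ind_{\CB_R}\|f\|_{L^2(\CB_R)}$.
\end{proof}

For $r=2$, this and \eqref{hbounds} give the implication
\begin{equation}\label{HtoL2}
\CH(t)\lesssim(1+t)^{-2a}\quad\Longrightarrow\quad\|w_kf(t)\|_{L^\infty_pL^2_x}\le C_k(1+t)^{-a}\ \text{ for all }k .
\end{equation}

\subsection{Low frequencies}
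Write $\CQ(J+f)=-Lf+\Gamma$, where $L$ is linear and $\Gamma$ collects the quadratic and cubic terms. The quartic terms cancel. We have $L=\nu_J-K$, where $\nu_J$ is the value of $\nu$ at $F=J$. After decreasing $c_0$, \eqref{Omega} gives $\nu_J\ge c_0\nu_0$. We split $K=K_R+K^R$ as before, so that $|K_Rh|\le\CK_R|h|$ and $|K^Rh|\le\CK^R|h|$.

Let $m=J(1-\hbar J)$. Let $\|\cdot\|_m$ and $(\cdot,\cdot)_m$ refer to $L^2(dp/m)$. For $h=m\chi$,
\[
(Lh,h)_m=\frac14\iint WJJ_*(1-\hbar J')(1-\hbar J'_*)\,|\Delta\chi|^2\,d\pi_p\,d\mu(p).
\]
So $L$ is bounded, self-adjoint and nonnegative. Let $\FP$ be the orthogonal projection onto $m\CN$. It is determined by five moments, so it also acts on functions that are $O(w_{-5})$. We have $L\FP=0$, $\FP L=0$ and $\FP\Gamma=0$.

\begin{lemma}\label{coer}
If $\FP S=0$, then $|(S,h)_m|\lesssim\|p^0S\|_m\,(Lh,h)_m^{1/2}$.
\end{lemma}

\begin{proof}
Write $h=m\chi$. Average the inequality
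\[
|\chi|^2\lesssim|\Delta\chi|^2+|\chi_*|^2+|\chi'|^2+|\chi'_*|^2
\]
over $\Omega$. Multiply by $m/p^0$ and integrate against $d\mu$ over $p^0>R\ge6$. On this set $m(p)\lesssim e^{-\vartheta(p^0+q^0)/4}m(u)$ for each $u\in\{q,p',q'\}$. By \eqref{Omega} and symmetry,
\[
\int_{p^0>R}w_{-2}\,m|\chi|^2dp\lesssim(Lh,h)_m+e^{-cR}\int w_{-2}\,m|\chi|^2dp .
\]
Fix $R$ large. Subtract from $\chi$ the element of $\CN$ given by Lemma \ref{rigid}. This changes neither $(S,h)_m$ nor $(Lh,h)_m$. We then have $\int w_{-2}\,m|\chi|^2dp\lesssim(Lh,h)_m$, and the claim follows from the Cauchy--Schwarz inequality.
\end{proof}

The function $\hat f$ need not belong to $L^2(dp/m)$. We therefore decompose it in the manner of Caflisch \cite{C}, keeping track of the conserved moments.

\begin{lemma}\label{low}
Suppose that $\CH(t)\lesssim(1+t)^{-2a}$ with $0\le a\le1$. Then $\hat f=(\FI-\FP)f_1+f_2$, where $|f_1|\lesssim(1+t)^{-2a}w_{-5}$ and
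\[
\|f_2(t)\|_m^2+\int_0^t(Lf_2,f_2)_m\,dt'\lesssim(1+|\xi|^2t)\Big(1+\int_0^t(1+t')^{-4a}dt'\Big),
\]
uniformly in $\xi$.
\end{lemma}

\begin{proof}
Each term of $\Gamma$ is a product of factors $J$ and $f$, at least two of which are $f$. It has factors at both $p$ and $q$, or at both $p'$ and $q'$. Put two factors $f$ in $L^2_x$ and any other factor in $L^\infty_x$. By \eqref{HtoL2}, Theorem \ref{uniform} and \eqref{algebra},
\[
|\hat\Gamma|\le\|\Gamma\|_{L^1_x}\le C_n(1+t)^{-2a}w_{-n}\qquad\text{for all }n .
\]
Fix $\xi$, and let $f_1$ solve
\[
\partial_tf_1+(i\xi\cdot\hat p+\nu_J)f_1=K^Rf_1+\hat\Gamma,\qquad f_1(0)=\hat f(0).
\]
For $k$ and $R$ large, Lemma \ref{small} and \eqref{conv} give $|f_1|\lesssim\varpi_{2a}$. This is the first bound.

The equation for $f_1$ implies $\partial_t\FP f_1=-\FP(i\xi\cdot\hat pf_1)-\FP K_Rf_1$. So $f_2=\hat f-(\FI-\FP)f_1$ satisfies $f_2(0)=\FP\hat f(0)$ and
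\[
\partial_tf_2+i\xi\cdot\hat pf_2+Lf_2=(\FI-\FP)K_Rf_1+i\xi\cdot\hat p\,\FP f_1-\FP(i\xi\cdot\hat pf_1).
\]
The data and the source lie in $L^2(dp/m)$. The operator $L$ is bounded both on this space and for the norm $\|\cdot\|_k$. So by uniqueness $f_2\in L^2(dp/m)$. Take the inner product with $f_2$, and apply Lemma \ref{coer} to the first source term. This gives
\[
\frac d{dt}\|f_2\|_m^2+(Lf_2,f_2)_m\lesssim(1+t)^{-4a}+|\xi|(1+t)^{-2a}\|f_2\|_m .
\]
Integrate, and use the Cauchy--Schwarz inequality in time.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}
We prove in turn the decay of the entropy, the pointwise decay, and the lower bounds.

\smallskip
{\bf Step 1. Decay of the entropy.} Suppose that $\CH\lesssim(1+t)^{-2a}$. For large $t$ we have $\Psi=f/m+O(f^2)$ on $\CB_{R_0}$. So \eqref{HtoL2} and Lemma \ref{low} bound $\hat\Psi$ for $|\xi|\le\varrho/\sqrt t$. Theorem \ref{lyap} then gives
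\[
\CH(t)\lesssim(1+t)^{-3/2}\Big(1+\int_0^t(1+t')^{-4a}dt'\Big).
\]
The H-theorem allows $a=0$. This gives $\CH\lesssim(1+t)^{-1/2}$, so we may take $a=1/4$. That gives $\CH\lesssim(1+t)^{-3/2}\log(2+t)$, so we may take $a=1/2$. We obtain $\CH\lesssim(1+t)^{-3/2}$. The $L^\infty_pL^2_x$ bound in \eqref{rates} now follows from \eqref{HtoL2}.

\smallskip
{\bf Step 2. Pointwise decay.} Let $Z$ be the left side in Lemma \ref{slave} for $r=\infty$ and $a=3/4$, and let $R$ be as in that lemma. For $p\in\CB_R$ and $R'\ge R$, \eqref{major} gives
\[
|f(X,p)|\lesssim e^{-ct}+\int_0^{t/p^0}e^{-c\la}\big(\CK^{R'}|f|+\CK_{R'}|f|\big)(X-\la p,p)\,d\la .
\]
We take the $L^2(\CB_R)$ norm in $p$. By Lemma \ref{small}, the term with $\CK^{R'}$ contributes $o(1)Z(1+t)^{-3/4}$ as $R'\to\infty$. For the other term we use $\CK_{R'}|f|\le C_{R'}|f|_2$, and we consider three ranges of $\la$.

The range $\la\le\delta$ contributes at most $C_{R'}\delta Z(1+t)^{-3/4}$. The range $\la\ge t/(2R)$ contributes at most $C_{R'}e^{-ct}$. In between, the point $X-\la p$ lies after time $t/2$. There we use \eqref{fflux} with $t/2$ as the initial time, and obtain $C_{R',\delta}\CH(t/2)^{1/2}$. By Step 1 and Lemma \ref{slave},
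\[
Z\le C_{R',\delta}+\big(o(1)+C_{R'}\delta\big)Z .
\]
Choose $R'$ large and then $\delta$ small. This bounds $Z$ independently of $T$, and completes the proof of \eqref{rates}.

\smallskip
{\bf Step 3. Optimality.} Take $a=3/4$ in Lemma \ref{low}. The conservation laws read
\[
\partial_t\FP\hat f+\FP(i\xi\cdot\hat p\,\FP\hat f)=-\FP\big(i\xi\cdot\hat p\,(\FI-\FP)(f_1+f_2)\big).
\]
The operator $\FP(i\xi\cdot\hat p)\FP$ is skew-adjoint. By Lemma \ref{coer}, the norm of the right side is at most
\[
C|\xi|\big((1+t)^{-3/2}+(Lf_2,f_2)_m^{1/2}\big).
\]
Let $t\ge1$, $\delta\le1$ and $|\xi|\le\delta/\sqrt t$. Lemma \ref{low} and the Cauchy--Schwarz inequality in time give
\[
\|\FP\hat f(t,\xi)\|_m\ge\|\FP\hat f(0,\xi)\|_m-C\delta .
\]
The function $\FP\hat f(0,\xi)$ is continuous, and by hypothesis it is nonzero at $\xi=0$. For small $\delta$, Plancherel's theorem therefore gives
\[
\int\|\FP f(t,x)\|_m^2\,dx\gtrsim t^{-3/2}.
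\]
The left side is at most $C\|w_5f\|^2_{L^\infty_pL^2_x}$, by Minkowski's inequality. It is also at most $C\CH(t)$, by \eqref{hbounds}, Theorem \ref{uniform} and the Cauchy--Schwarz inequality. This proves the reverse inequalities. \qed

\end{document}
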